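\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}

\title[Random walks and the type problem with unbounded cuffs]{Random walks and the type problem for pants decompositions with unbounded cuffs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bordenave, Dong and \v Sari\'c proved that a Riemann surface with an upper-bounded pants decomposition is parabolic exactly when the dual graph, weighted by cuff lengths, is recurrent. We remove the upper bound. To arbitrary lengths and twists we attach an explicit network, equal to the dual graph in the bounded case, whose recurrence is equivalent to ergodicity of the geodesic flow. Pants with long cuffs contribute many vertices, and we show that no local construction with boundedly many vertices per pair of pants can detect the type.

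As an application, a flute surface with non-decreasing cuff lengths $\ell_n$ can be made parabolic by twisting if and only if $\liminf(\ell_{n+1}-\ell_n)=0$. This disproves a conjecture of Kahn and Markovi\'c. When the increments are bounded, almost every choice of twists is parabolic if and only if $\sum\ell_n^{-2}=\infty$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X=\mathbb H/\Gamma$ be a hyperbolic Riemann surface of infinite topological type. Apart from funnels and half-planes, $X$ is a union of geodesic pairs of pants, which may have punctures (see \cite{AR,BS}). It is described by the lengths $\ell(\alpha)$ and the twists of their boundary geodesics $\alpha$, the {\it cuffs}. A surface with a funnel has a Green's function, so we assume that there are no funnels. Half-planes are allowed.

\vspace{5pt}
{\em The type problem.} We call $X$ {\it parabolic}, and write $X\in O_G$, if it has no Green's function. This is equivalent to recurrence of Brownian motion and to ergodicity of the geodesic flow (see \cite{Sullivan}). Let $\mathcal G$ be the dual graph, with a vertex for each pair of pants and an edge for each cuff. Bordenave, Dong and \v Sari\'c \cite[Theorem 1.1]{BDS} proved that if the cuff lengths are bounded above, then $X\in O_G$ if and only if $\mathcal G$ with conductances $\ell(\alpha)$ is recurrent. For unbounded cuffs this fails, because the type depends on the twists.

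Our main result is a criterion for all lengths and twists. Fix an integer $m\ge2$. We build a network $\N$ in three steps.

\begin{enumerate}[(1)]
\item {\it Graphs.} Let $P$ be a pair of pants with boundary lengths $\ell_1\ge\ell_2\ge\ell_3$, where a puncture has length $0$. If $\ell_1<\ell_2+\ell_3$, let $\Theta_P$ be the theta graph with edge lengths $(\ell_i+\ell_j-\ell_k)/2$. Otherwise let $\Theta_P$ be the dumbbell with loops of lengths $\ell_2,\ell_3$ joined by an edge of length $(\ell_1-\ell_2-\ell_3)/2$. Edges of length $0$ are allowed. On the sphere, $\Theta_P$ has three faces, with perimeters $\ell_i$. Let $\pi:\partial P\to\Theta_P$ wrap each cuff around its face, preserving length and orientation. We normalize $\pi$ as follows: when an edge separates two faces, the feet of the corresponding seam (simple orthogeodesic) go to its midpoint.

\item {\it Vertices.} On an edge of length $b$, mark the points at distance $\log k$ from either end, for all integers $k$ with $m\le k\le e^{b/2}-1$. The marks cut the graphs $\Theta_P$ into {\it pieces}, which are the vertices of $\N$. A piece containing a vertex of $\Theta_P$ is a {\it core}. The {\it size} $s(v)$ is $1$ if $v$ is a core, and is the length of $v$ otherwise.

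\item {\it Conductances.} Each mark gives an edge of conductance $1$ between the pieces it separates. Almost every point $x$ of a cuff lies over a piece $v_+(x)$ on one side and a piece $v_-(x)$ on the other; this is where the twist enters. The cuff gives an edge between $v$ and $w$ whose conductance is the length of $\{x:v_+(x)=v,\ v_-(x)=w\}$ divided by $\max(s(v),s(w))$.
\end{enumerate}

\begin{thm}\label{thm:main}
For every geodesic pants decomposition of $X$ and every $m\ge2$, the Brownian motion on $X$ is recurrent if and only if the random walk on $\N$ is recurrent.
\end{thm}

If all cuffs have length at most $2\log m$, there are no marks and $\N$ is $\mathcal G$ with conductances $\ell(\alpha)$. Thus Theorem \ref{thm:main} contains \cite[Theorem 1.1]{BDS}, which we do not use. For unbounded cuffs, Basmajian, Hakobyan and \v Sari\'c \cite{BHS} gave sufficient conditions for parabolicity. The characterizations by lengths and twists that we know of require a reflection symmetry (see \cite{BHS,PS,Fl}). The discretization of Kanai \cite{Kanai} needs a positive injectivity radius, and that of Lyons and Sullivan \cite{LS} is not local.

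Theorem \ref{thm:main} also gives two tests on $\mathcal G$ itself. Cut a cuff $\alpha$ at all points that lie over a vertex of the graph on either side, and let $g_i$ be the lengths of the resulting arcs. Let $L(\alpha)$ be the largest cuff length of the pants adjacent to $\alpha$. Put
$$
c^+(\alpha)=\sum_i\sinh\frac{g_i}2\le\sinh\frac{\ell(\alpha)}2,\qquad c^-(\alpha)=\min(1,\ell(\alpha))\,e^{-L(\alpha)/2}.
$$

\begin{cor}\label{cor:dual}
If $(\mathcal G,c^+)$ is recurrent, then $X\in O_G$. If $(\mathcal G,c^-)$ is transient, then $X\notin O_G$.
\end{cor}

\vspace{5pt}
{\em Flute surfaces.} A (tight) {\it flute} $X(\ell,t)$ is glued from pants $P_0,P_1,\dots$, where $P_0$ has two punctures and a cuff $\alpha_1$, and $P_n$ has one puncture and cuffs $\alpha_n,\alpha_{n+1}$. The cuff $\alpha_n$ has length $\ell_n$ and relative twist $t_n\in\mathbb R/\mathbb Z$. We always take $(\ell_n)$ non-decreasing. By \cite[Theorems 1.4 and 1.5]{BHS}, {\it every} choice of twists is parabolic if and only if $\sum e^{-\ell_n/2}=\infty$.

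Kahn and Markovi\'c conjectured that {\it some} choice of twists is always parabolic (see \cite[Conjecture 1.1]{HPS} and \cite[Question 1.9(3)]{BHS}). A stronger version asks for twists in $\{0,1/2\}$ \cite[Conjecture 1.8]{HPS}. Hakobyan, Pandazis and \v Sari\'c \cite{HPS} proved this when the lengths may be enlarged, and when $\ell_{n+1}=\ell_n$ infinitely often. Both conjectures fail, already for $\ell_n=n$.

\begin{thm}\label{thm:KM}
For a non-decreasing positive sequence $(\ell_n)$, the following are equivalent:
\begin{enumerate}[(i)]
\item $X(\ell,t)\in O_G$ for some twists $t_n$;
\item $X(\ell,t)\in O_G$ for some twists $t_n\in\{0,1/2\}$;
\item $\liminf_n(\ell_{n+1}-\ell_n)=0$.
\end{enumerate}
\end{thm}

The new implication is (i)$\Rightarrow$(iii), while (iii)$\Rightarrow$(ii) follows quickly from \cite{HPS}. A third threshold appears for {\it almost every} choice of twists.

\begin{thm}\label{thm:random}
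Let $(\ell_n)$ be non-decreasing, and let the $t_n$ be independent and uniform in $\mathbb R/\mathbb Z$.
\begin{enumerate}[(i)]
\item If $\sum\ell_n^{-2}=\infty$, then almost surely $X(\ell,t)\in O_G$.
\item If $\sum\ell_n^{-2}<\infty$ and $\sup_n(\ell_{n+1}-\ell_n)<\infty$, then almost surely $X(\ell,t)\notin O_G$.
\end{enumerate}
\end{thm}

Statement (ii) is false without the bound on the increments (Proposition \ref{prop:jumps}), and we do not determine the almost sure type for all sequences with unbounded increments. In \cite[\S1]{HPS} the authors ask for explicit conditions under which a flute is of the first kind (has no half-plane) but is not parabolic. Random twists provide such flutes.

\begin{cor}\label{cor:power}
Let $\ell_n=n^p$. If $0<p\le1/2$, almost every flute $X(\ell,t)$ is parabolic. If $1/2<p<1$, almost every one is of the first kind and not parabolic, although some are parabolic. If $p\ge1$, none is parabolic.
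\end{cor}

One would like to keep the graph $\mathcal G$ in Theorem \ref{thm:main}, and only let its conductances depend on the nearby twists. This is impossible, even after a bounded enlargement of $\mathcal G$ (see Definition \ref{def:rule} for the precise setting).

\begin{thm}\label{thm:nogo}
Let $K,R\ge1$. Suppose that each flute is assigned a network with $K$ vertices per pair of pants and with edges only within a pair of pants or between adjacent ones. Suppose that each conductance depends only on the sequence of lengths and on the twists at most $R$ steps away. Then there are a parabolic and a non-parabolic flute, with the same lengths, whose networks have the same type.
\end{thm}

\vspace{5pt}
{\em Dirichlet integrals.} Theorem \ref{thm:main} comes from a comparison of energies. Let $\Lambda$ be the union of the cuffs. For a function $u$ on the pieces, write $u_\pm=u\circ v_\pm$, $s_\pm=s\circ v_\pm$ and $\sigma=\max(s_+,s_-)$. The energy of $u$ in $\N$ is
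\begin{equation}\label{eq:energy}
\E(u)=\sum_{\text{marks}}(\text{jump of }u)^2+\int_\Lambda\frac{(u_+-u_-)^2}{\sigma}\,dx .
\end{equation}
Let $\D(f)=\int_X|\nabla f|^2$. The {\it cell} $\hat v$ of a piece $v\subset\Theta_P$ is the set of points of $P$ whose nearest point in $\partial P$ lies over $v$. Consider the function equal to $u(v)$ on each cell $\hat v$ and to $0$ outside the pants. Let $Su$ be its convolution, in the universal cover, with a fixed smooth radial probability kernel that is supported in the unit disk and positive at the center.

\begin{thm}\label{thm:energy}
There is a constant $C$, depending only on $m$, with the following properties.
\begin{enumerate}[(i)]
\item If $f$ is Lipschitz on $X$ and $u(v)$ is the mean of $f$ over $\pi^{-1}(v)$, then $\E(u)\le C\D(f)$.
\item If $u$ has finite support, then $\D(Su)\le C\E(u)$.
\end{enumerate}
\end{thm}

Unlike \cite{BDS}, we do not use quadratic differentials. The graph $\Theta_P$ is the spine of Bowditch and Epstein \cite{BE}, and the cells are unions of leaves of the orthogeodesic foliation (see \cite{CF}). Away from the cores the cells are roughly squares, and the conductances are those of a finite volume scheme (see \cite{EGH}). Part (i) is then a trace inequality. The difficulty in (ii) is that cells of very different sizes face each other across a cuff, and a unit disk can meet arbitrarily many pants. For this reason we do not interpolate between cells. We smooth a step function and estimate the result by its total variation.

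\vspace{5pt}
{\em Organization of the paper.} Section \ref{sec:spine} describes the spine. The two parts of Theorem \ref{thm:energy} are proved in Sections \ref{sec:trace} and \ref{sec:smooth}, and Theorem \ref{thm:main} and Corollary \ref{cor:dual} in Section \ref{sec:type}. Section \ref{sec:flute} contains the applications to flutes, and Section \ref{sec:nogo} the proof of Theorem \ref{thm:nogo}.

\section{The spine of a pair of pants}\label{sec:spine}

Unless stated otherwise, the positive constants $c,C$ and those implicit in $\asymp$ depend only on $m$. We write $|\cdot|$ for length. Let $d$ be the distance in $\Theta_P$ to the nearest vertex. We also regard $d$ and $s$ as functions on $\partial P$. A piece other than a core, whose closest point to a vertex has $d=\log k$, has length between $\log(1+1/k)$ and $2\log(1+2/k)$. On a core, $d\le\log(m+1)$. Hence
\begin{equation}\label{eq:size}
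s\asymp e^{-d},\qquad s\le2,\qquad |v|\le Cs(v),\qquad \sum_{v\subset\Theta_P}s(v)^2\le C,\qquad\int_{\partial P}s\,dx\le C.
\end{equation}

Let $\Sigma\subset P$ be the set of points with at least two shortest paths to $\partial P$. For $x\in\partial P$, let $r(x)\in(0,\infty]$ be the length of the perpendicular to $\partial P$ from $x$ to $\Sigma$. If $\pi(x)$ is interior to an edge, let $x^*$ be the other point over $\pi(x)$.

\begin{lem}\label{lem:spine}
The perpendiculars from $x$ and $x^*$ end at the same point of $\Sigma$, and
$$
\tfrac12e^{-d(x)}\le\tanh r(x)\le1/\cosh d(x).
$$
\end{lem}

\begin{proof}
The set $\Sigma$ lifts to the Voronoi diagram of the boundary geodesics of the universal cover of $P$. It is a finite graph onto which $P$ retracts, with geodesic edges, vertices of degree at least three, and at least one edge running into each cusp (see \cite{BE}). Reflection in a lifted edge exchanges the two nearest boundary geodesics. So the two projections of an edge to $\partial P$ have equal length, which we take as the length of the edge.

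Add at each cusp a vertex carrying a loop of length $0$. We get a connected graph on the sphere with degrees at least three and with three faces, of perimeters $\ell_1,\ell_2,\ell_3$. By Euler's formula it is a theta graph, a dumbbell or a figure eight, and we view the last as a dumbbell with a bridge of length $0$. The perimeters determine the type and the edge lengths, so the graph is $\Theta_P$. The reflection of $P$ in its seams reverses each edge that separates two faces. It therefore fixes the perpendiculars through the midpoint, and these form the seam. Thus the projection along perpendiculars is $\pi$, which proves the first claim.

Let $\eta$ be the distance from a boundary geodesic and $x$ the arc length along it. In these coordinates an edge has an equation $\tanh\eta=A\cosh x+B\sinh x$. So $\tau=\tanh r$ satisfies $\tau''=\tau$ along each edge. At a cusp, $\tau=1$. Any other vertex is at distance $r$ from three disjoint half-planes, each seen under the angle $2\arccos\tanh r$, so there $1/2\le\tau\le1$. By the maximum principle, on an edge of length $b$ the function $\tau$ is between $1/2$ and $1$ times $\cosh(b/2-d)/\cosh(b/2)$. This ratio is between $e^{-d}$ and $1/\cosh d$.
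\end{proof}

If $\sin\phi=\tanh\eta$, the hyperbolic metric is $\cosh^2\!\eta\,(dx^2+d\phi^2)$. Hence $P\setminus\Sigma$ is conformally the Euclidean region
\begin{equation}\label{eq:model}
\{(x,\phi):x\in\partial P,\ 0\le\phi<\Phi(x)\},\qquad\Phi=\arcsin\tanh r\asymp s.
\end{equation}
The top points over $x$ and $x^*$ are identified in $P$, and the cell $\hat v$ is the part over $\pi^{-1}(v)$.

\section{From the surface to the network}\label{sec:trace}

Let $f$ and $u$ be as in Theorem \ref{thm:energy}(i). Write $f_I$ for the mean of $f$ over $I$, and $\D_v$ for its Dirichlet integral over $\hat v$. We use two estimates in the model \eqref{eq:model}. The Cauchy--Schwarz inequality on the vertical segments over $x$ and $x^*$ gives
\begin{equation}\label{eq:vert}
\int_{\pi^{-1}(v)}|f(x)-f(x^*)|^2dx\le Cs(v)\D_v .
\end{equation}
If $I\subset\partial P$ is an arc on which $\Phi\ge c|I|$, the trace and Poincar\'e inequalities on a rectangle of fixed shape give, after scaling,
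\begin{equation}\label{eq:hor}
\int_I|f-f_I|^2dx\le C|I|\int_{I\times(0,c|I|)}|\nabla f|^2 .
\end{equation}

\begin{lem}\label{lem:var}
For every piece $v$ we have $\int_{\pi^{-1}(v)}|f-u(v)|^2dx\le Cs(v)\D_v$.
\end{lem}

\begin{proof}
Since $u(v)$ is the mean, it is enough to prove this with any constant in place of $u(v)$. If $v$ is not a core, then $\pi^{-1}(v)$ consists of two arcs $I,I^*$, and the constant $f_I$ works by \eqref{eq:vert} and \eqref{eq:hor}.

Let $v$ be a core. It is a union of at most six {\it half-edges}. Each runs from a vertex to the first mark on its edge, or to the midpoint if there is no mark. Write $h\sim h'$ if some component $I$ of $\pi^{-1}(v)$ runs along both $h$ and $h'$. Every component has $|I|\le C$ and $\Phi\ge c$, so \eqref{eq:hor} applies to it (cut it open if it is a circle). With \eqref{eq:vert}, this gives $\int_{\pi^{-1}(h)}|f-f_I|^2\le C\D_v$ whenever $I$ runs along $h$. For half-edges of positive length, let $f_h$ be the mean over $\pi^{-1}(h)$. It follows that
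\begin{equation}\label{eq:half}
\int_{\pi^{-1}(h)}|f-f_h|^2\le C\D_v,\qquad\min(|h|,|h'|)\,|f_h-f_{h'}|^2\le C\D_v\quad\text{if }h\sim h'.
\end{equation}

Let $h_0$ be a longest half-edge of $v$, and let $h$ be another one. If $v$ contains only one of the two trivalent vertices, then $h\sim h_0$. If it contains both, it contains an edge $e$ joining them, and the halves of $e$ are related to all half-edges. Suppose that neither $h$ nor $h_0$ lies in $e$. Contracting $e$ gives a planar figure eight, and half-edges that are consecutive around its vertex are related. So either $h\sim h_0$, or $h\sim h_0'\sim h_0$, where $h_0'$ is the half-edge at the other end of the edge of $h_0$. As $|h_0'|=|h_0|\ge|h|$, in all cases \eqref{eq:half} gives $|h|\,|f_h-f_{h_0}|^2\le C\D_v$. Hence the constant $f_{h_0}$ works.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}(i)]
By Lemma \ref{lem:var},
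$$
\int_\Lambda\frac{(u_+-u_-)^2}\sigma\le2\int_\Lambda\frac{(f-u_+)^2}{s_+}+2\int_\Lambda\frac{(f-u_-)^2}{s_-}\le C\sum_v\D_v\le C\D(f).
$$
Let a mark separate $v$ from $w$. Both pieces contain a segment of length $\delta\asymp s(v)\asymp s(w)$ ending at the mark. Let $I$ be an arc of length $2\delta$ over these two segments. By \eqref{eq:hor} and Lemma \ref{lem:var}, both $\delta|u(v)-f_I|^2$ and $\delta|u(w)-f_I|^2$ are at most $C\delta(\D_v+\D_w)$. So $|u(v)-u(w)|^2\le C(\D_v+\D_w)$. Each piece touches at most six marks, and summing completes the proof.
\end{proof}

\section{From the network to the surface}\label{sec:smooth}

The two perpendiculars over a mark form a {\it rib}, which separates two cells. At a mark $d\ge\log2$, so $\tanh r\le4/5$. By Lemma \ref{lem:spine}, the rib has length $\asymp e^{-d}$. Let $Z$ be the union of the cuffs and the ribs. Define a weight $\omega$ on $Z$, equal to $\sigma$ on the cuffs and, on each rib, to the length of that rib. Tildes denote lifts to $\mathbb H$, and integrals over $Z$ are taken with respect to arc length.

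\begin{lem}\label{lem:weight}
For every disk $B\subset\mathbb H$ of radius $1$ we have $\int_{\tilde Z\cap B}\omega\le C$.
\end{lem}

\begin{proof}
Let $B_a$ be the concentric disk of radius $a$. At each point of $\tilde\Lambda\cap B_a$, and on each side, draw the perpendicular segment of length $cs_\pm$. For small $c$ this length is less than $\min(r,1)$, by Lemma \ref{lem:spine}. So the segments have disjoint interiors and lie in $B_{a+1}$. The area element is $\cosh\eta\,dx\,d\eta\ge dx\,d\eta$, hence
\begin{equation}\label{eq:area}
\int_{\tilde\Lambda\cap B_a}(s_++s_-)\le C\,\mathrm{Area}(B_{a+1}).
\end{equation}
This bounds the contribution of the cuffs.

Consider a lifted rib that meets $B$. Let $v$ be the piece next to its mark on the side of the midpoint of the edge. Let $I$ be a lifted arc over $v$ starting at an endpoint of the rib. The rib contributes at most the square of its length, which is at most $Cs(v)^2=C\int_Is$. The arc $I$ lies in $B_C$, and each such arc, with its side, is used by at most two ribs. So \eqref{eq:area} bounds the contribution of the ribs as well.
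\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}(ii)]
Let $f$ be the step function whose convolution is $Su$. It vanishes outside finitely many cells, so $\tilde f$ has locally bounded variation. By Lemma \ref{lem:spine} it does not jump across $\Sigma$, so it jumps only along $Z$. If $j$ is the absolute value of the jump, then \eqref{eq:energy} says that $\E(u)=\int_Zj^2/\omega$.

Let $B$ be the unit disk about a lift of $z\in X$. Convolution preserves constants, so the Poincar\'e inequality for functions of bounded variation gives
\begin{equation}\label{eq:BV}
|\nabla Su(z)|\le C\inf_{a\in\mathbb R}\int_B|\tilde f-a|\le C\int_{\tilde Z\cap B}j .
\end{equation}
By Cauchy--Schwarz and Lemma \ref{lem:weight}, $|\nabla Su(z)|^2\le C\int_{\tilde Z\cap B}j^2/\omega$. We integrate over $z\in X$ and unfold, and obtain $\D(Su)\le C\,\mathrm{Area}(B)\int_Zj^2/\omega\le C\E(u)$.
\end{proof}

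Call $u$ {\it $\lambda$-Lipschitz} if $|u(v)-u(w)|\le\lambda\max(s(v),s(w))$ for all neighbors $v,w$ in $\N$.

\begin{lem}\label{lem:lip}
\begin{enumerate}[(i)]
\item Let $h$ be $1$-Lipschitz on each $\Theta_P$, and suppose that its pullbacks to the two sides of each cuff differ by at most $C\sigma$. Evaluating $h$ at one point of each piece gives a $C'$-Lipschitz function on $\N$.
\item If $u$ is $\lambda$-Lipschitz, the edges with both endpoints in a set $A$ contribute at most $C\lambda^2\sum_{v\in A}s(v)^2$ to $\E(u)$.
\item If $u$ is $\lambda$-Lipschitz and has finite support, then $|\nabla Su|\le C\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from $|v|\le Cs(v)$. In (ii), the marks contribute at most $6\lambda^2\sum_As(v)^2$ and the cuffs at most $2\lambda^2\sum_As(v)|v|$. In (iii) we have $j\le C\lambda\omega$, and we apply \eqref{eq:BV} and Lemma \ref{lem:weight}.
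\end{proof}

\section{Recurrence and the type problem}\label{sec:type}

We recall the Dirichlet principle (see \cite[Theorem 5.1]{Gr} and \cite[Chapter 2]{LP}). The surface $X$ is parabolic if and only if there are compactly supported Lipschitz functions that equal $1$ on a given compact set with interior and have arbitrarily small Dirichlet integral. A connected, locally finite network is recurrent if and only if there are finitely supported functions that equal $1$ on a given finite non-empty set and have arbitrarily small energy. The choice of the set does not matter. Transience is also equivalent to the existence of a unit flow to infinity with finite energy.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a pair of pants $P$. Suppose that $X\in O_G$. Then $X$ has no half-plane, so each compact set meets finitely many pants. Take a compactly supported $f$ with $f=1$ near $\partial P$ and $\D(f)$ small. The function $u$ of Theorem \ref{thm:energy}(i) has finite support, equals $1$ on $\Theta_P$ and has small energy. So $\N$ is recurrent.

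Suppose that $\N$ is recurrent. Take a finitely supported $u$ with $u=1$ on $\Theta_P$ and $\E(u)$ small. By truncation we may assume that $0\le u\le1$. On a fixed closed disk in $P$ we then have $Su\ge c_0>0$, with $c_0$ independent of $u$. By Theorem \ref{thm:energy}(ii), $\min(1,Su/c_0)$ has small Dirichlet integral. It is supported in the union of a compact set and finitely many cusps. A puncture has zero capacity, so we can cut the function off in these cusps at an arbitrarily small cost. Hence $X\in O_G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dual}]
On a cuff $\alpha$, by \eqref{eq:size}, $1/\sigma$ is comparable to the exponential of the distance to the nearest cut point. So $\int_\alpha dx/\sigma\asymp\sum_i(e^{g_i/2}-1)\asymp c^+(\alpha)$. Test functions that are constant on each $\Theta_P$ now prove the first claim.

For the second, let $u$ be a function on $\N$, and let $\bar u(P)$ be its value at a chosen piece of $\Theta_P$. Let $\E_P$ be the part of $\E(u)$ that comes from the marks of $\Theta_P$. Suppose that $\alpha$ joins $P$ and $Q$. There are at most $6e^{L(\alpha)/2}$ marks on $\Theta_P$, so $|u-\bar u(P)|^2\le6e^{L(\alpha)/2}\E_P$ there, and similarly for $Q$. Averaging the triangle inequality over $\alpha$ gives
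$$
c^-(\alpha)|\bar u(P)-\bar u(Q)|^2\le3\int_\alpha(u_+-u_-)^2+18(\E_P+\E_Q).
$$
So $\bar u$ has energy at most $C\E(u)$ in $(\mathcal G,c^-)$. Thus $(\mathcal G,c^-)$ is recurrent whenever $\N$ is.
\end{proof}

We will also use a standard variant of the Dirichlet principle.

\begin{lem}\label{lem:bounded}
Suppose that finitely supported functions $u_k$ have bounded energies, and that at each vertex $u_k=1$ for all large $k$. Then $\N$ is recurrent.
\end{lem}

\begin{proof}
Suppose that $\theta$ is a unit flow of finite energy. For large $k$ its pairing with the gradient of $u_k$ has absolute value $1$. This gradient eventually vanishes on any finite set of edges, so the pairing tends to $0$ by Cauchy--Schwarz, a contradiction.
\end{proof}

\section{Applications to flute surfaces}\label{sec:flute}

\subsection{The network of a flute}

Put $a_n=\ell_{n+1}-\ell_n\ge0$ and $\Theta_n=\Theta_{P_n}$. For $n\ge1$, the graph $\Theta_n$ is a loop, which we identify with $\alpha_n$, together with a {\it spike} of length $a_n/2$ attached at a point $p_n\in\alpha_n$. Its vertices are $p_n$ and the tip of the spike. Thus $\alpha_{n+1}$ is obtained from $\alpha_n$ by inserting at $p_n$ an arc $J_n$ of length $a_n$, which folds onto the spike. Let $q_n:\alpha_{n+1}\to\alpha_n$ be the map that collapses $J_n$.

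The midpoint of $J_{n-1}$ and the point $p_n$ are the feet on $\alpha_n$ of the seams going to the punctures. By the definition of the twist, the signed distance between them is $t_n\ell_n$. We measure $t_1$ from the foot of a seam of $P_0$.

On $\alpha_n$, let $v_-$ refer to $\Theta_{n-1}$ and $v_+$ to $\Theta_n$. Each $x\in\alpha_n\setminus\{p_n\}$ has a unique {\it successor} $x'=q_n^{-1}(x)\notin J_n$, and $v_-(x')=v_+(x)$. The successor map is injective and preserves arc length measure. The next lemma is the random path method (see \cite[Chapter 2]{LP}).

\begin{lem}\label{lem:path}
Let $x_n\in\alpha_n$, $1\le n\le N$, be random points with densities $\rho_n$, such that $v_+(x_n)=v_-(x_{n+1})$ almost surely. If $u=1$ on $\Theta_0$ and $u=0$ on $\Theta_N$, then
$$
1\le\E(u)\sum_{n\le N}\int_{\alpha_n}\sigma\rho_n^2 .
$$
\end{lem}

\begin{proof}
By telescoping, $1\le\sum_n|u_+-u_-|(x_n)$. Take expectations and apply Cauchy--Schwarz.
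\end{proof}

\subsection{The conjecture of Kahn and Markovi\'c}

\begin{proof}[Proof of Theorem \ref{thm:KM}]
Clearly (ii) implies (i). To deduce (ii) from (iii) we use \cite[Theorem 4.1]{HPS}. It states that a flute with non-decreasing lengths, with $t_n=1/2$ along an infinite sequence $n_1<n_2<\cdots$ and $t_n=0$ otherwise, is parabolic if
$$
\sum_ke^{-S_k/2}=\infty,\qquad S_k=\ell_{n_k}-\ell_{n_{k-1}}+\dots\pm\ell_{n_1}.
$$
Under (iii) we can choose $n_{2j}=n_{2j-1}+1$ with $\sum_ja_{n_{2j-1}}<\infty$. Then $S_{2j}$ is bounded, and (ii) follows.

Now suppose that (iii) fails, say $a_n\ge a>0$ for $n\ge n_0$, and fix any twists. Here constants may depend on the surface. Let $u$ have finite support, and let $A$ be the sum of $u(v)^2$ over all cores. We prove that $A\le C\E(u)$. This shows that $\N$ is transient, so that (i) fails.

Going from a core $v_0$ toward the midpoint of an edge, we meet pieces $v_1,v_2,\dots$ with $s(v_j)\le C/j$. Hardy's inequality gives $\sum_jj^{-2}|u(v_j)-u(v_0)|^2\le4\sum_j|u(v_j)-u(v_{j-1})|^2$. Summing over all such chains,
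$$
\int_\Lambda(s_+u_+^2+s_-u_-^2)\le C\sum_vs(v)^2u(v)^2\le C(A+\E(u)).
$$
We also have $\sigma(u_++u_-)^2\le8(s_+u_+^2+s_-u_-^2)+2\sigma(u_+-u_-)^2$ and $\sigma\le2$. As in Cheeger's inequality, Cauchy--Schwarz now gives
\begin{equation}\label{eq:cheeger}
\int_\Lambda|u_+^2-u_-^2|\le C\,\E(u)^{1/2}(A+\E(u))^{1/2}.
\end{equation}

Let $v$ be a core of $\Theta_n$ with $n\ge n_0$. It contains an end of the spike, so the set $J_v$ of points of $J_n$ over $v$ has length at least $\min(a,\log2)$. Almost every $x_{n+1}\in J_v$ has iterated successors $x_k\in\alpha_k$, and telescoping gives
$$
u(v)^2\le\sum_{k>n}|u_+^2-u_-^2|(x_k).
$$
A successor never lies in the arc just inserted, so the sequences coming from different cores are disjoint. We integrate over $J_v$ and sum over $v$. The part $A'$ of $A$ with $n\ge n_0$ therefore satisfies $A'\le C\int_\Lambda|u_+^2-u_-^2|$. Only finitely many cores are missing from $A'$ and $\N$ is connected, so $A\le C(A'+\E(u))$. With \eqref{eq:cheeger} we get $A+\E(u)\le C\E(u)^{1/2}(A+\E(u))^{1/2}$, and hence $A\le C\E(u)$.
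\end{proof}

\subsection{Random twists}

In this subsection the twists are independent and uniform. So, given $t_1,\dots,t_{n-1}$, the point $p_n$ is uniform on $\alpha_n$. Put $\kappa=2-2\tanh1>0$.

\begin{lem}\label{lem:cutoff}
Let $n_0<n_1$ with $\ell_{n_0}>2$, and let $H=\kappa(n_1-n_0)/(2\ell_{n_1})$. With probability at least $1-\ell_{n_1}e^{-H}$, there is a $(C/H)$-Lipschitz function $u$ with values in $[0,1]$ such that $u=1$ on $\Theta_n$ for $n<n_0$ and $u=0$ on $\Theta_n$ for $n\ge n_1-1$.
\end{lem}

\begin{proof}
We define positive functions $g_n$ on $\alpha_n$ with $\log g_n$ $1$-Lipschitz, starting from $g_{n_0}=1$. Let $\bar g_n$ be the continuous function that equals $g_n$ outside $W_n=(p_n-1,p_n+1)$ and solves $g''=g$ in $W_n$. The ratio of its two boundary values lies in $[e^{-2},e^2]$. So on $W_n$ we have $\bar g_n=Ae^x+Be^{-x}$ with $A,B\ge0$, and $\log\bar g_n$ is $1$-Lipschitz. Put $g_{n+1}=\bar g_n\circ q_n$.

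Let $M_n$ be the mean of $g_n$ over $\alpha_n$, and let $\gamma=g_n(p_n-1)+g_n(p_n+1)$. Then $\int_{W_n}\bar g_n=\gamma\tanh1$ and $\bar g_n(p_n)=\gamma/(2\cosh1)$. Given the earlier twists, both $\gamma$ and $\int_{W_n}g_n$ have expectation $2M_n$. Therefore
$$
\ell_{n+1}\,\mathbb EM_{n+1}=\Big(\ell_n-\kappa+\frac{a_n}{\cosh1}\Big)\mathbb EM_n\le(\ell_{n+1}-\kappa)\,\mathbb EM_n ,
$$
and so $\mathbb EM_{n_1}\le e^{-2H}$. Since $\log g_{n_1}$ is $1$-Lipschitz and $\int_{-1}^1e^{-|x|}dx>1$, we have $\max g_{n_1}\le\ell_{n_1}M_{n_1}$. By Markov's inequality, $\max g_{n_1}\le e^{-H}$ with probability at least $1-\ell_{n_1}e^{-H}$. Assume that this holds.

For $n_0\le n<n_1$, let $h=\min(H,-\log\bar g_n)$ on the loop of $\Theta_n$, and extend it as a constant along the spike. Put $h=0$ on the earlier graphs and $h=H$ on the later ones. By convexity $\bar g_n\le1$, so $0\le h\le H$. By our assumption, $h=H$ on $\Theta_{n_1-1}$. The two pullbacks of $h$ to $\alpha_n$ agree outside $W_n$, and differ by at most $2$ on $W_n$, where $\sigma\ge c$. Evaluate $h$ on the pieces as in Lemma \ref{lem:lip}(i), and take $u=1-h/H$.
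\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:random}]
(i) If $(\ell_n)$ is bounded, apply Corollary \ref{cor:dual}. Otherwise let $N_k$ be the number of elements of $I_k=\{n:2^k\le\ell_n<2^{k+1}\}$. Call $k\ge2$ good if $N_k\ge2^{3k/2}$. The series $\sum N_k4^{-k}$ diverges and its other terms have a finite sum, so it diverges over the good $k$.

For good $k$, apply Lemma \ref{lem:cutoff} to the interval $I_k$. Here $H\asymp N_k2^{-k}\ge2^{k/2}$. By the Borel--Cantelli lemma, almost surely we obtain a function $u_k$ for every large good $k$. By Lemma \ref{lem:lip}(ii) and \eqref{eq:size},
$$
\E(u_k)\le CN_k/H^2\le C4^k/N_k .
$$
The functions $u_k$ vary along disjoint sets of edges. A finite convex combination of them, with weights proportional to $1/\E(u_k)$, equals $1$ on $\Theta_0$ and has energy $(\sum1/\E(u_k))^{-1}$. This can be made arbitrarily small, so $\N$ is recurrent.

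(ii) Let $a=\sup a_n$ and choose $m$ with $\log m>a+2$. Then, for $n\ge1$, a single core of $\Theta_n$ contains the spike and all points within distance $2$ of it. Put $\epsilon=\min(1,\ell_1/2)$. Constants may depend on $a$ and $\epsilon$.

Fix the twists and an integer $N$. Let $z_N$ be uniform on $\alpha_N$ and put $z_n=q_n(z_{n+1})$. Let $\xi$ be independent of $z_N$ and uniform on $[0,\epsilon]$, and put $x_n=z_n+\xi$. If the arc $[z_{n+1},x_{n+1}]$ misses $J_n$, then $x_{n+1}$ is the successor of $x_n$. Otherwise both points lie over the core of $\Theta_n$. So Lemma \ref{lem:path} applies. Let $Q_N$ be the sum appearing there.

For $x\in\alpha_n$ and $k\ge n$, let $Y_k$ be the proportion of $\alpha_k$ that the collapsing maps send into $[x-\epsilon,x]$. Then $\rho_n(x)=Y_N/\epsilon$. Now let the twists be random, and condition on $t_1,\dots,t_n$. This determines $\sigma$ on $\alpha_n$. It also determines $Y_n$ and $Y_{n+1}$, which are at most $(1+a)/\ell_n$. For $k>n$, the length $\ell_kY_k$ increases by $a_k$ with conditional probability $Y_k$ and is otherwise unchanged. This is a P\'olya urn: $(Y_k)_{k>n}$ is a martingale, and its increments have conditional variance at most $Y_ka_k^2/\ell_{k+1}^2$. Since
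$$
\sum_{k>n}\frac{a_k^2}{\ell_{k+1}^2}\le a\sum_{k>n}\Big(\frac1{\ell_k}-\frac1{\ell_{k+1}}\Big)\le\frac a{\ell_n},
$$
we get $\mathbb E[Y_N^2\mid t_1,\dots,t_n]\le C/\ell_n^2$. As $\int_{\alpha_n}\sigma\le C$, it follows that $\mathbb EQ_N\le C\sum\ell_n^{-2}$. By Fatou's lemma, $Q=\liminf Q_N$ is almost surely finite. Every finitely supported $u$ with $u=1$ on $\Theta_0$ satisfies $\E(u)\,Q\ge1$, so $\N$ is transient.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:power}]
By Theorems \ref{thm:KM} and \ref{thm:random}, it remains to exclude half-planes when $p<1$. Apply Lemma \ref{lem:cutoff} with $n_0$ fixed and $n_1\to\infty$, so that $H\asymp n_1^{1-p}$. Almost surely we obtain a function $u$ for all large $n_1$. At a fixed point of $P_0$ we have $Su\ge c_0>0$, and $Su=0$ at all points farther than $1$ from the pants. Since $|\nabla Su|\le C/H\to0$ by Lemma \ref{lem:lip}(iii), there are no such points.
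\end{proof}

\begin{prop}\label{prop:jumps}
Let $(\ell_n)$ be the non-decreasing sequence that takes the value $L_k=2^{2^k}$ exactly $L_k^{3/2}$ times, for each $k\ge1$. Then $\sum\ell_n^{-2}<\infty$, but almost surely $X(\ell,t)\in O_G$.
\end{prop}

\begin{proof}
The sum is $\sum L_k^{-1/2}$. Apply Lemma \ref{lem:cutoff} to the interval $[n_0,n_1]$ on which $\ell_n=L_k$. Then $H\asymp L_k^{1/2}=L_{k-1}$, and almost surely we obtain a function $u_k$ for all large $k$.

The graphs $\Theta_n$ with $n_0\le n<n_1$ are copies of $\alpha_{n_0}$. On them, let $y$ be the distance to the arc $\alpha_{n_0}\setminus J_{n_0-1}$, which has length $L_{k-1}$. On $\Theta_{n_0-1}$ let $y$ be the distance to the loop, and on the earlier graphs let $y=0$. Evaluate $y$ on the pieces. Then $u_k'=u_k\max(0,1-y/H)$, extended by $0$, is $(C/H)$-Lipschitz and equals $1$ on $\Theta_n$ for $n<n_0-1$.

The edges along which $u'_k$ varies have their endpoints in $\Theta_{n_0-2}$, in $\Theta_{n_0-1}$, or among the pieces of the above copies that meet a fixed arc of length $CH$. In one copy, the sum of $s(v)^2$ over these pieces has expectation at most $CH/L_k$, because $p_n$ is uniform. By Lemma \ref{lem:lip}(ii), $\E(u_k')$ is bounded by a random variable with expectation at most $CH^{-2}(1+L_k^{1/2}H)\le C$. Fatou's lemma and Lemma \ref{lem:bounded} complete the proof.
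\end{proof}

\section{Networks with boundedly many vertices per pair of pants}\label{sec:nogo}

\begin{definition}\label{def:rule}
Let $V_0,V_1,\dots$ be disjoint sets of $K$ vertices. For $n\ge1$, let $E_n$ consist of one edge for each pair of vertices in $V_{n-1}\cup V_n$. A $(K,R)$-rule assigns to each flute conductances in $[0,\infty)$ on these edges, so that those on $E_n$ depend only on $n$, the sequence of lengths, and the twists $t_j$ with $|j-n|\le R$. The resulting network is called transient if one of its components is transient.
\end{definition}

We construct flutes whose type depends on sums of distant twists modulo $1$, and then show that a rule cannot keep track of these sums. Let $N\ge3$ be odd, $M\ge2$, $G=2R+5$ and $B=MG$. Constants in this section may depend on these numbers.

For $k\ge0$, {\it block} $k$ consists of the indices $kB<n\le(k+1)B$, and on it we put $\ell_n=L_k=(8N)^k$. Divide each block into $M$ segments of $G$ indices. The twists at the middle indices of the segments form a {\it word} $w=(w_1,\dots,w_M)$ with letters in $\frac1N\mathbb Z/\mathbb Z$. The first two twists of each block are $1/2$, and all remaining twists are $0$. A word is {\it balanced} if $\sum w_i=0$.

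\begin{lem}\label{lem:words}
If all the words are balanced, the flute is parabolic. If none is balanced, it is not parabolic.
\end{lem}

\begin{proof}
The maps $q_n$ identify the cuffs of block $k$ with one circle $C_k=\mathbb R/L_k\mathbb Z$. We take as origin the point from which $t_{kB+1}$ is measured, and let $o_k=L_k/2$. Then $p_{kB+1}=o_k$. Every other $p_n$ in the block is a multiple of $L_k/N$. Since $N$ is odd, these multiples are at distance at least $L_k/(2N)$ from $o_k$. The circle $C_{k+1}$ is obtained by inserting an arc at $p=L_k\sum w_i$, and $o_{k+1}$ is the successor of the antipode of $p$.

Suppose that no word is balanced. Let $x_1$ be uniform on $\alpha_1$, and let $x_n$ be its iterated successors. In block $k\ge1$ they avoid $J_{kB}$, so they are within $L_{k-1}/2$ of $o_k$. Hence they are at distance at least $3L_{k-1}$ from the multiples of $L_k/N$, including $p$. The same holds for the antipode of $p$, because $p\ne0$. The collapsing maps are $1$-Lipschitz. So, for $n$ in block $k+1$, the point $x_n$ is at distance at least $3L_{k-1}$ from $\{p_n\}\cup J_{n-1}$, and $\sigma(x_n)\le Ce^{-3L_{k-1}}$. The densities are at most $1/\ell_1$, so the sums in Lemma \ref{lem:path} are bounded and $\N$ is transient.

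Suppose that all words are balanced. For $n$ in block $k$, let $y$ be the distance to $o_k$ in $\Theta_n$. Each spike is attached at the antipode of $o_k$, so these functions agree across the cuffs. Evaluate $y$ on the pieces as in Lemma \ref{lem:lip}(i). Let $\chi$ equal $1$ on $(-\infty,1]$, equal $0$ on $[2,\infty)$, and be linear in between. For a large integer $T$, put $u_T=1$ on $\Theta_0$ and
$$
u_T=\chi(k/T)\,\chi(y-\log T)\quad\text{in block }k.
$$
By Lemma \ref{lem:bounded} it suffices to bound $\E(u_T)$. We treat the variation of the two factors separately.

The first factor changes, by $1/T$, across $T$ cuffs of the form $\alpha_{kB+1}$. On these, $1/\sigma\le Ce^y$, and only the part with $y\le\log T+C$ matters. The contribution is at most $T\cdot T^{-2}\cdot CT=C$.

By Lemma \ref{lem:lip}(ii), the second factor contributes at most $C\sum s(v)^2$, summed over the pieces with $|y-\log T|\le C$ in the blocks $k\le2T$. In one graph the sizes of these pieces have a bounded sum, so that graph contributes at most $C$ times the largest of these sizes. For $\Theta_{kB+1}$ this is at most $C/T$, giving a total of $C$. On the other graphs of block $k$ we have $y\le L_{k+1}/2$, and the vertices have $y\ge L_k/(2N)$. They contribute nothing if $L_{k+1}/2<\log T-C$. They contribute at most $Ce^{-L_k/(4N)}$ if $L_k\ge4N\log T$. Since $L_k$ grows geometrically, boundedly many blocks remain, and each contributes at most $C$.
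\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nogo}]
Fix a $(K,R)$-rule. Put $W=2^{8K^4}$ and $N=2W+1$, and choose $M$ so large that
\begin{equation}\label{eq:count}
N^{M-1}>W^{M-1}(2K^2MGN)^{2K^2}.
\end{equation}
Consider the edges $E_n$ with $n$ in block $k$. For $n$ in the $i$-th segment, their conductances depend only on $w_i$. Call the vertices of $V_{kB}\cup V_{(k+1)B}$ {\it terminals}. For distinct terminals $x,y$, let $\beta_w(x,y)$ be the largest $\theta$ such that $x$ and $y$ are joined in the block by edges of conductance at least $\theta$. At most $2K^2BN$ values of conductances can occur in the block. So there are at most $(2K^2BN)^{2K^2}$ arrays $\beta_w$.

We claim that some balanced word and some unbalanced word have the same array. The proof is the cut-and-paste argument from automata theory. Fix an array $\beta$, and suppose that $F=\{w:\beta_w=\beta\}$ contains only balanced words. For $1\le i<M$, define the {\it state} of $w$ at time $i$ as follows. For each entry $\theta$ of $\beta$, record which pairs in $V_{kB}\cup V_{kB+iG}$ are joined in the first $i$ segments by edges of conductance $\ge\theta$, and which by edges of conductance $>\theta$. There are at most $W$ states. The state and the remaining letters determine whether $w\in F$. If two words of $F$ have the same state at time $i$, exchanging their first $i$ letters keeps them in $F$, so they have the same sum $w_1+\dots+w_i$. Thus each partial sum takes at most $W$ values on $F$, and $F$ has at most $W^{M-1}$ elements. There are $N^{M-1}$ balanced words, so the claim follows from \eqref{eq:count}.

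Choose such a pair of words in each block. By Lemma \ref{lem:words}, the balanced words give a parabolic flute and the unbalanced words give a non-parabolic one. It remains to show that their networks have the same type.

Suppose that one of them is transient. Every infinite component contains a terminal, so there is a unit flow of finite energy from a terminal to infinity. Let $\mathcal I_k$ be its energy in block $k$, which has at most $D=2K^2B$ edges. In this block, decompose the flow without cancellation into at most $D$ flows along cycles and along simple paths between terminals. A path from $x$ to $y$ has an edge of conductance at most $\beta(x,y)$, so its weight $\gamma$ satisfies $\gamma^2\le\beta(x,y)\mathcal I_k$. Discard the cycles, and replace each path by a simple path with the same endpoints in block $k$ of the other network, along edges of conductance at least $\beta(x,y)$. The new flow has the same divergence, and its energy in block $k$ is at most $D^3\mathcal I_k$. So the other network is transient as well.
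\end{proof}

\end{document}
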